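\documentclass[runningheads,envcountsame]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\ap}{ap}
\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\slk}{slack}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{Erd\H{o}s's Alternating Path Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
An \emph{alternating path} on a set of red and blue points is a non-crossing polygonal path whose vertices alternate in color.
A \emph{separated matching} is a set of disjoint segments between the points that are all crossed by one line.
Around 1989, Erd\H{o}s asked how many vertices an alternating path can be guaranteed to have on $n$ red and $n$ blue points in convex position.
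The answer was known to lie between $(1+\varepsilon)n$, for a small $\varepsilon>0$, and $(4-2\sqrt2)n+o(n)$.

We show that it is $(4-2\sqrt2)n+\Theta(n/\log n)$.
We also solve the related necklace folding problem: the guaranteed size of a bichromatic or of a monochromatic separated matching is $(2-\sqrt2)n+\Theta(n/\log n)$.
For all three parameters, we determine the leading term for every ratio of the two colors.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Consider $N=r+b$ points in convex position, of which $r\geq1$ are red and $b\geq1$ are blue.
Using straight-line segments between these points, we form
\begin{itemize}
 \item \emph{alternating paths}, i.e., non-crossing paths in which consecutive vertices have different colors, and
 \item \emph{separated matchings}, i.e., sets of pairwise disjoint segments that are all crossed by a common line.
\end{itemize}
A matching is \emph{bichromatic} if each of its segments joins points of different colors, and \emph{monochromatic} if each of its segments joins points of the same color.
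Let $\ap(r,b)$ be the largest number such that every coloring admits an alternating path with that many vertices.
Likewise, $\sm_-(r,b)$ and $\sm_+(r,b)$ denote the number of segments that can be guaranteed in a bichromatic and in a monochromatic separated matching, respectively.

The problem of estimating $\ap(n,n)$ was posed by Erd\H{o}s around 1989, see~\cite[p.~409]{bmp-05}.
Cutting the point set into two halves shows $\ap(n,n)\geq n$, and Erd\H{o}s conjectured the truth to be $3n/2+o(n)$.
Abellanas et al.~\cite{aght-03} and Kyn\v{c}l, Pach, and T\'oth~\cite{kpt-08} refuted this with the upper bound $4n/3+\mathcal{O}(\sqrt n)$, which the latter authors conjectured to be asymptotically tight.
This in turn was refuted by Cs\'oka, Bl\'azsik, Kir\'aly, and Lenger~\cite{cbkl-22}, who proved $\ap(n,n)\leq(4-2\sqrt2)n+o(n)$.
The lower bound was raised to $n+\Omega(\sqrt{n/\log n})$ in~\cite{kpt-08}, to $n+\Omega(\sqrt n)$ by Hajnal and M\'esz\'aros (see~\cite{m-11}), and to $(1+\varepsilon)n$ for a small absolute constant $\varepsilon>0$ by Mulzer and Valtr~\cite{mv-20}.
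The bounds of~\cite{cbkl-22} and~\cite{mv-20} are the best previous ones; see~\cite{s-26} for a recent account.

Both of these bounds are proved via separated matchings, whose study is also known as the \emph{necklace folding problem}.
Bichromatic separated matchings are the antipalindromic subsequences of a circular binary word.
In this form they arose in work of Lyngs{\o} and Pedersen~\cite{lp-99} on protein folding.
The monochromatic variant corresponds to palindromic subsequences and was studied by M\"ullner and Ryzhikov~\cite{mr-19}.
For large $n$, both $\sm_-(n,n)$ and $\sm_+(n,n)$ were known to lie between $(1/2+\varepsilon)n$ and $(2-\sqrt2)n+o(n)$, again by~\cite{mv-20} and~\cite{cbkl-22}.

We close these gaps with an idea from linear layouts.
To determine the local queue number of $K_N$, Felsner, Merker, Ueckerdt, and Valtr~\cite{fmuv-21} view edges as cells of a grid, queues as monotone chains, and a vertex as the \emph{hook} formed by its row and its column.
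Their lower bound charges every edge to its row or to its column and adds up the charges over all hooks.
In a $k$-local layout, the $2k$ vertices closest to the ends of the vertex ordering cause a total deficit of about $k^2$.
This leaves room for only about $2kN-k^2$ edges and gives $k\geq(1-1/\sqrt2)N-\mathcal{O}(1)$.

If there is no bichromatic separated matching with more than $k$ segments, then the bichromatic pairs can be covered by $k$ monotone chains on a torus, and we can charge them in the same way.
A circle has no ends, so the deficit must come from elsewhere.
We find it at the ends of the monochromatic runs, which we peel off repeatedly until $2k$ points are gone.
Their hooks again lose $k^2$ in total, whatever the coloring is.

\subsubsection*{Outline.}
Section~\ref{sec:prel} translates separated matchings into height functions on the grid.
In Section~\ref{sec:matchings}, we prove a lower bound for both kinds of separated matchings and then construct colorings that come within $\mathcal{O}(N/\log N)$ of it.
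Section~\ref{sec:paths} transfers the two bounds to alternating paths.

\subsubsection*{Our results.}
The constant in Erd\H{o}s's problem is $4-2\sqrt2\approx1.17157$, and we also find the order of the next term.
Logarithms are binary, and all implied constants are absolute.

\begin{theorem}\label{thm:paths}
For every $n\geq1$ we have $\ap(n,n)>(4-2\sqrt2)n$, and
\[
 \ap(n,n)=(4-2\sqrt2)\,n+\Theta\Big(\frac{n}{\log n}\Big).
\]
In general, $\ap(r,b)=2N-2\sqrt{r^2+b^2}+\mathcal{O}(N/\log N)$ with a positive error term.
\end{theorem}

The two kinds of separated matchings have the same leading term when the colors are balanced.
For unbalanced colors, they follow different formulas.

\begin{theorem}\label{thm:matchings}
Both $\sm_-(n,n)$ and $\sm_+(n,n)$ equal $(2-\sqrt2)n+\Theta(n/\log n)$.
For all $1\leq r\leq b$ and $N=r+b$, we have
\begin{align*}
 \sm_-(r,b)&=N-\sqrt{r^2+b^2}+\mathcal{O}(N/\log N),\\
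 \sm_+(r,b)&=\begin{cases}
  N-\sqrt{2rb}+\mathcal{O}(N/\log N)&\text{if } b\leq2r,\\
  b/2+\mathcal{O}(N/\log N)&\text{if } b\geq2r.
 \end{cases}
\end{align*}
The error term is positive for $\sm_-$ and at least $-1$ for $\sm_+$.
\end{theorem}

\section{Preliminaries}
\label{sec:prel}

Let the points be $v_1,\ldots,v_N$ in clockwise order, with indices modulo $N$.
We identify points with their indices and write a coloring as an $N$-periodic map $c\colon\ZZ\to\{+1,-1\}$.
If a subset $W$ of the points contains both colors, then a \emph{run} of $W$ is a maximal set of equally colored points of $W$ that are cyclically consecutive within $W$.
The runs of $c$ are those of the whole point set.

To treat both kinds of matchings at once, we fix a sign $\sigma\in\{+1,-1\}$.
A pair $(p,q)\in\ZZ^2$ is \emph{marked} if $c(p)c(q)=\sigma$.
We set $m(p,q)=1$ for marked pairs and $m(p,q)=0$ otherwise.
Pairs taken modulo $N$ are called \emph{cells}, and the cell $(p,q)$ lies in \emph{column} $p$ and \emph{row} $q$.
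The number $M$ of marked cells is $2rb$ for $\sigma=-1$ and $r^2+b^2$ for $\sigma=+1$.
We define $\lambda\in(0,1)$ by
\begin{equation}\label{eq:lambda}
 \lambda N=N-\sqrt{N^2-M},\qquad\text{so that}\qquad M/N^2=2\lambda-\lambda^2.
\end{equation}
For $r\leq b$, the inequality $\lambda N\leq r$ always holds if $\sigma=-1$, and it is equivalent to $b\leq2r$ if $\sigma=+1$.

A set of $k$ segments is a separated matching if and only if it can be written as $v_{p_1}v_{q_1},\ldots,v_{p_k}v_{q_k}$ with
\begin{equation}\label{eq:rainbow}
 p_k<\cdots<p_1<q_1<\cdots<q_k<p_k+N.
\end{equation}
Let $\sm_\sigma(c)$ be the largest $k$ for which \eqref{eq:rainbow} can be satisfied by marked pairs $(p_i,q_i)$.
Then $\sm_\sigma(r,b)$ is the minimum of $\sm_\sigma(c)$ over all colorings with $r$ red and $b$ blue points.

In the language of linear layouts, \eqref{eq:rainbow} describes a \emph{rainbow}.
Heath and Rosenberg~\cite{hr-92} observed that an ordered graph whose rainbows have at most $k$ edges splits into $k$ queues according to nesting depth.
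We need a cyclic version of this.
A \emph{height function with step $K$} for $c$ is a map $f\colon\ZZ^2\to\ZZ$ such that for all $p,q$
\begin{enumerate}[(H1),leftmargin=*]
 \item $f(p,q)\geq f(p+1,q)$ and $f(p,q)\geq f(p,q-1)$,
 \item $f(p-N,q)=f(p,q+N)=f(p,q)+K$, and
 \item $f(p,q)\geq f(p+1,q-1)+m(p,q)$.
\end{enumerate}
The marked pairs of one height form a monotone chain, and there are at most $K$ such chains modulo $N$.

\begin{proposition}\label{prop:height}
Every coloring $c$ has a height function with step $K=\sm_\sigma(c)+(1+\sigma)/2$.
\end{proposition}
\begin{proof}
Let $k=\sm_\sigma(c)$.
For $0\leq q-p<N$, let $f(p,q)$ be the size of a largest rainbow of marked pairs with all indices in $[p,q]$.
Extend $f$ to $\ZZ^2$ by $f(p,q+N)=f(p,q)+K$.
Since $f(p+N,q+N)=f(p,q)$, we get (H2).
Hence it suffices to check (H1) and (H3) for $0\leq q-p<N$.

If the pair $(p',q')$ on the right-hand side has $p'\leq q'$, then the inequality is immediate from the definition.
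Otherwise $f(p',q')\leq k-K\leq0$, and $q\in\{p,p+1\}$.
For $q=p+1$ we have $f(p,q)=m(p,q)$.
For $q=p$ we have $f(p,q)=0$ and $m(p,q)=K-k$.
In both cases the inequality follows.
\qed
\end{proof}

The \emph{$t$-fold blow-up} of $c$ is the coloring $p\mapsto c(\lfloor p/t\rfloor)$ of $tN$ points.
It has $t^2M$ marked cells and as many runs as $c$.

\begin{proposition}\label{prop:blowup}
If $c$ has a height function with step $K$, then its $t$-fold blow-up has one with step $tK$.
\end{proposition}
\begin{proof}
Given a height function $f$ for $c$, let
\[
 \tilde f(p,q)=\sum_{u=0}^{t-1}f\Big(\Big\lfloor\frac{p+u}{t}\Big\rfloor,\Big\lfloor\frac{q-u}{t}\Big\rfloor\Big).
\]
Properties (H1) and (H2) carry over term by term.
With $P=\lfloor p/t\rfloor$ and $Q=\lfloor q/t\rfloor$, the difference $\tilde f(p,q)-\tilde f(p+1,q-1)$ telescopes to $f(P,Q)-f(P+1,Q-1)\geq m(P,Q)$, which is (H3).
\qed
\end{proof}

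\section{Bichromatic and Monochromatic Separated Matchings}
\label{sec:matchings}

We begin with the lower bounds of Theorem~\ref{thm:matchings}.
The second-order term depends on the coloring only through its number of runs.

\begin{lemma}\label{lem:LB}
Let $c$ be a coloring with $R$ runs, and let $K=\sm_\sigma(c)+(1+\sigma)/2$.
If $K\leq\min\{r,b\}$, then
\[
 K\geq\lambda N+\frac{\lambda^2N}{192\log R}.
\]
\end{lemma}

Given a height function $f$ with step $K$, we assign two \emph{weights} to every cell,
\[
 x(p,q)=f(p,q)-f(p+1,q)\quad\text{and}\quad y(p,q)=f(p+1,q)-f(p+1,q-1).
\]
They are nonnegative by (H1) and well-defined modulo $N$ by (H2).
Moreover, (H2) and (H3) give
\begin{equation}\label{eq:weights}
 \sum_{p=1}^Nx(p,q)=K,\qquad\sum_{q=1}^Ny(p,q)=K,\qquad x(p,q)+y(p,q)\geq m(p,q).
\end{equation}
Thus every marked cell is paid for by its row or by its column.
This is our counterpart of the left-longest and right-shortest edges of~\cite{fmuv-21}, and it yields $M\leq2KN$.
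To gain another $K^2$, we locate weights that have a large sum but lie on few marked cells.

For a non-constant $N$-periodic map $\chi\colon\ZZ\to\{+1,-1\}$, let $Z(\chi)$ be the set of points $z$ with $\chi(z)\neq\chi(z+1)$.
We call $\chi$ a \emph{pattern} if the product $c(z)\chi(z)$ is the same for all $z\in Z(\chi)$.
Its \emph{defect} $d(\chi)$ is the number of points at which $\chi$ and $c$ differ.
In the hook of each $z\in Z(\chi)$, the pattern \emph{selects}
\begin{itemize}
 \item the weights $x(p,z)$ with $\chi(p)c(z)=-\sigma$ and
 \item the weights $y(z,q)$ with $c(z)\chi(q)=-\sigma$.
\end{itemize}

\begin{lemma}\label{lem:pattern}
The weights selected by a pattern $\chi$ sum to $K\,|Z(\chi)|$.
Exactly $d(\chi)\,|Z(\chi)|$ of them belong to marked cells.
\end{lemma}
\begin{proof}
The number $\ell=|Z(\chi)|$ is even.
List the integers that represent points of $Z(\chi)$ as $\cdots<z_0<z_1<\cdots$, so that $z_{i+\ell}=z_i+N$.
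The map $\chi$ is constant on each interval $(z_{i-1},z_i]$, and both $\chi(z_i)$ and $c(z_i)$ alternate with $i$.
Hence $\chi(z_i)c(z_j)=c(z_i)\chi(z_j)$, and this product equals $-\sigma$ for exactly one parity of $i+j$.

The selected weights therefore fall into disjoint groups, one for each pair $(i,j)$ modulo $\ell$ with that parity.
The group of $(i,j)$ has the sum
\[
 \sum_{p=z_{i-1}+1}^{z_i}x(p,z_j)+\sum_{q=z_{j-1}+1}^{z_j}y(z_i,q)
 =f(z_{i-1}+1,z_j)-f(z_i+1,z_{j-1}).
\]
Fix $e=i+j$ and add these up for $i=1,\ldots,\ell$.
The result telescopes to
\[
 f(z_0+1,z_{e-1})-f(z_0+1+N,z_{e-1}-N)=2K.
\]
There are $\ell/2$ choices for $e$ modulo $\ell$, so the total is $K\ell$.

A weight $x(p,z)$ with $z\in Z(\chi)$ is selected and lies on a marked cell if and only if $c(p)\neq\chi(p)$ and $c(z)=\sigma c(p)$.
This leaves $d(\chi)$ choices for $p$ and then $\ell/2$ choices for $z$.
The same count applies to the weights $y(z,q)$.
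\qed
\end{proof}

We now need many patterns of small defect whose sets $Z(\chi)$ are disjoint.
They come from a peeling process, which is a two-sided version of the $10$-elimination used for box-ball systems~\cite{yyt-03}.
Its first round gains a term of order $R^2$.
A gain of this order from pairs of run ends was already obtained by Mulzer and Valtr~\cite{mv-20}, who proved that a balanced coloring with $R\geq4$ runs has $\sm_-(c)\geq n/2+R^2/(32n)$.

\begin{lemma}\label{lem:peeling}
Let $c$ have $R$ runs, all of even size, and a height function with step $K$, where $5R\leq K\leq\min\{r,b\}$.
Then
\[
 M\leq2KN-K^2+R^2-\frac{(K-5R)^2}{96\log R}.
\]
\end{lemma}
\begin{proof}
Let $W_1$ be the set of all points.
In round $s=1,2,\ldots$, we call the points of $W_s$ the \emph{survivors}.
Let $R_s$ be the number of runs of $W_s$, let $F_s$ consist of the first points of these runs, and let $E_s$ consist of their last points.
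The round removes these points, i.e., $W_{s+1}=W_s\setminus(E_s\cup F_s)$.
Each run loses two points, and runs can vanish or merge but cannot split.
So all runs keep an even size, $E_s$ and $F_s$ are disjoint, and $R=R_1\geq R_2\geq\cdots$.
We write $S_s=R_1+\cdots+R_{s-1}$.
Before round $s$, exactly $S_s$ points of each color have been removed.

A \emph{gap} is a maximal arc of removed points.
The points removed in one round come in pairs, each consisting of the last point of a run and the first point of the next run.
The two points of a pair have different colors, and no survivor lies between them.
By induction,
\begin{enumerate}[(i)]
 \item every gap contains equally many red and blue points.
\end{enumerate}
As long as $S_s<K$, both colors have survivors and $R_s$ is defined.
We stop as soon as $S_s=K$ or $S_s+R_s>K$, and we denote this final value of $S_s$ by $S$.
Then
\begin{equation}\label{eq:S}
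 K-R<S\leq K.
\end{equation}

Each round $s$ that is carried out provides two patterns.
\begin{itemize}
 \item Let $\chi_s(p)$ be the color of the first survivor at or after $p$.
 Then $Z(\chi_s)=E_s$.
 The map $\chi_s$ agrees with $c$ on all survivors and is constant on each gap.
 So it is a pattern, and $d(\chi_s)=S_s$ by (i).
 \item Let $\chi'_s(p)$ be the color of the last survivor strictly before $p$.
 Then $Z(\chi'_s)=F_s$.
 The map $\chi'_s$ differs from $c$ on $F_s$, agrees with $c$ on the other survivors, and is constant on each gap.
 So it is a pattern, and $d(\chi'_s)=R_s+S_s=S_{s+1}$.
\end{itemize}
Call a weight \emph{selected} if one of these patterns selects it.
All sets $E_s$ and $F_s$ are pairwise disjoint, so no weight is selected twice.
By Lemma~\ref{lem:pattern},
\begin{enumerate}[(i),start=2]
 \item the selected weights sum to $2KS$, and
 \item the number of selected weights on marked cells is
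 \[
  \sum_sR_s(S_s+S_{s+1})=\sum_s(S_{s+1}^2-S_s^2)=S^2.
 \]
\end{enumerate}
If $a\in\{0,1,2\}$ of the two weights of a cell $(p,q)$ are selected, we define
\[
 \slk(p,q)=(\text{sum of the unselected weights of }(p,q))+(a-1)\,m(p,q).
\]
This is nonnegative by \eqref{eq:weights}.
All weights together sum to $2KN$, so (ii) and (iii) show that the total slack is
\begin{equation}\label{eq:total}
 \Sigma=2KN-2KS+S^2-M=2KN-K^2+(K-S)^2-M.
\end{equation}
Together with \eqref{eq:S}, the bound $\Sigma\geq0$ already gives $M\leq2KN-K^2+R^2$, which accounts for the leading terms in our theorems.
The rest of the proof shows
\begin{equation}\label{eq:goal}
 \Sigma\geq\frac{(S-4R)^2}{96\log R}.
\end{equation}
As $S-4R>K-5R\geq0$, the lemma follows from \eqref{eq:S}, \eqref{eq:total}, and \eqref{eq:goal}.

Let $w$ and $w'$ be the two weights of a cell, in either order.
From \eqref{eq:weights} and the definition of slack we read off that
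\begin{enumerate}[(i),start=4]
 \item if $w$ is selected, then $w\geq m-\slk$,
 \item if $w$ is not selected, then $w\leq m+\slk$, and
 \item if $w'$ is selected and $w$ is not, then $w=\slk$.
\end{enumerate}

We divide the rounds into consecutive \emph{phases}.
A phase that begins with $\rho$ runs lasts as long as $R_s>3\rho/4$, or until the process stops.
Fix such a phase, let $L$ be its number of rounds, and consider the $\rho$ runs present at its beginning.
Call one of them \emph{extinct} if it has no survivor at the start of the last round of the phase.
Since runs do not split, fewer than $\rho/4$ are extinct.
Call a run \emph{good} if neither it nor its clockwise successor is extinct.
An extinct run spoils one run of each color, so more than $\rho/4$ runs of each color are good.
Writing $c(A)$ for the color of a run $A$, we obtain at least $\rho^2/8$ ordered pairs $(A,B)$ of good runs with $c(A)c(B)=\sigma$, where $A=B$ is allowed.

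Fix such a pair, and represent the arcs spanned by $A$ and by $B$ as intervals of integers.
Suppose that round $s$ is the $h$-th round of the phase, and let $\alpha_h$ and $\beta_h$ be the last survivors of $A$ and of $B$ in this round.
As $A$ is good, the next survivor after $\alpha_h$ lies in the successor of $A$.
Hence $\alpha_h\in E_s$, and likewise $\beta_h\in E_s$.
In particular, $\alpha_1>\cdots>\alpha_L$ and $\beta_1>\cdots>\beta_L$.
The pattern $\chi_s$ equals $c(A)$ on $[\alpha_L,\alpha_h]$ and $-c(A)$ on $(\alpha_h,\alpha_1]$, and the analogous statement holds for $B$.
Consequently, for $p\in[\alpha_L,\alpha_1]$ and $q\in[\beta_L,\beta_1]$,
\begin{enumerate}[(i),start=7]
 \item $x(p,\beta_h)$ is selected if and only if $p>\alpha_h$, and $y(\alpha_h,q)$ is selected if and only if $q>\beta_h$.
\end{enumerate}

Now let $1\leq i<j\leq L$, and set $I=(\alpha_j,\alpha_i]$ and $J=(\beta_j,\beta_i]$.
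We have
\begin{equation}\label{eq:rectangle}
 \sum_{p\in I}x(p,\beta_j)+\sum_{q\in J}y(\alpha_j,q)
 =\sum_{p\in I}x(p,\beta_i)+\sum_{q\in J}y(\alpha_i,q),
\end{equation}
because both sides telescope to $f(\alpha_j+1,\beta_i)-f(\alpha_i+1,\beta_j)$.
The cells in \eqref{eq:rectangle} lie on the boundary of the rectangle $[\alpha_j,\alpha_i]\times[\beta_j,\beta_i]$.
They are distinct, except that $(\alpha_i,\beta_i)$ occurs twice on the right.
Since $c(\alpha_i)=c(\alpha_j)$ and $c(\beta_i)=c(\beta_j)$, the two sides have the same number $\mu$ of terms on marked cells.
Let $\Sigma_1$ and $\Sigma_2$ be the total slack of the cells on the left and on the right, counting each cell once.

By (vii), all weights on the left are selected.
So the left side is at least $\mu-\Sigma_1$ by (iv).
No weight on the right is selected, so (v) applies to each of them, and for some cells we can do better.
For $i<h<j$, the cells $(\alpha_h,\beta_i)$ and $(\alpha_i,\beta_h)$ are marked, and their other weights $y(\alpha_h,\beta_i)$ and $x(\alpha_i,\beta_h)$ are selected by (vii).
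For each of these cells, (vi) improves on (v) by $1$.
The cell $(\alpha_i,\beta_i)$ contributes $2$ to $\mu$, while its two weights sum to $1+\slk(\alpha_i,\beta_i)$.
Hence the right side is at most $\mu-2(j-i-1)-1+\Sigma_2$, and we conclude that
\[
 \Sigma_1+\Sigma_2\geq2(j-i)-1.
\]

We use this for $i=1,\ldots,\lfloor L/2\rfloor$ and $j=L+1-i$.
The corresponding rectangles are strictly nested, so their boundaries are disjoint.
Together these boundaries carry slack at least
\[
 \sum_{i=1}^{\lfloor L/2\rfloor}(2L+1-4i)=\frac{L(L-1)}2.
\]
Different pairs $(A,B)$ use disjoint sets of cells.
The phase thus exhibits slack at least $\rho^2(L-1)^2/16$.
Every cell used for it has a coordinate that is removed during the phase, so no cell is used for more than two phases.

Let there be $T$ phases, with parameters $(\rho_1,L_1),\ldots,(\rho_T,L_T)$.
From $2\leq\rho_u\leq(3/4)^{u-1}R$ we get $\sum_u\rho_u\leq4R$ and $T\leq1+\log_{4/3}(R/2)\leq3\log R$.
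Also $S\leq\sum_u\rho_uL_u$.
By the Cauchy--Schwarz inequality,
\[
 \Sigma\geq\frac1{32}\sum_{u=1}^T\rho_u^2(L_u-1)^2
 \geq\frac1{32T}\Big(\sum_{u=1}^T\rho_u(L_u-1)\Big)^2
 \geq\frac{(S-4R)^2}{96\log R},
\]
which is \eqref{eq:goal}.
\qed
\end{proof}

Blowing up removes both the parity assumption and the error terms in $R$.

\begin{proof}[of Lemma~\ref{lem:LB}]
Note that $K\geq1$.
By Propositions~\ref{prop:height} and~\ref{prop:blowup}, Lemma~\ref{lem:peeling} applies to the $t$-fold blow-up of $c$ for every even $t\geq5R$.
It gives
\[
 t^2M\leq t^2(2KN-K^2)+R^2-\frac{(tK-5R)^2}{96\log R}.
\]
Dividing by $t^2$ and letting $t\to\infty$, we obtain
\[
 (N-K)^2\leq N^2-M-\frac{K^2}{96\log R}.
\]
We have $\sqrt{A-B}\leq\sqrt A-B/(2N)$ whenever $0\leq B\leq A\leq N^2$.
With \eqref{eq:lambda}, this yields $K\geq\lambda N+K^2/(192N\log R)$.
In particular $K\geq\lambda N$, and inserting this on the right proves the lemma.
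\qed
\end{proof}

For the upper bounds of Theorem~\ref{thm:matchings}, we follow the design of Cs\'oka et al.~\cite{cbkl-22}.
The circle is cut into arcs that oscillate on different scales, and each arc is sprinkled with ``dust'' whose scales are ordered the opposite way.
Words of this type were used earlier by Bukh, Guruswami, and H{\aa}stad~\cite{bgh-17} for deletion codes, and~\cite{cbkl-22} also contains variants for the range $N/3\leq r\leq2N/3$.
Our version uses dust densities that are optimal for the given ratio of the colors.
Moreover, consecutive scales differ only by a factor of $2$, which leaves room for $\Theta(\log N)$ arcs.

\begin{lemma}\label{lem:UB}
Suppose that $\lambda N\leq\min\{r,b\}$, and let $s\geq1$ be an integer.
There is a coloring $c$ with $r$ red points, $b$ blue points, and at most $2^{3s+4}$ runs such that
\[
 \sm_\sigma(c)\leq\lambda N+\frac{19N}{s}+2^{3s+3}.
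\]
\end{lemma}
\begin{proof}
For a color $\gamma\in\{+1,-1\}$, let $\pi_\gamma\in\{r/N,b/N\}$ be its prescribed share.
Let $\kappa_\gamma=\pi_{\sigma\gamma}$ be the share of the color it may be matched to.
All these numbers are at least $\lambda$.
Since $\sum_\gamma\pi_\gamma\kappa_\gamma=M/N^2$, equation \eqref{eq:lambda} gives $\sum_\gamma(\pi_\gamma-\lambda)(\kappa_\gamma-\lambda)=\lambda^2$.
We set
\[
 \delta_\gamma=\frac{\kappa_\gamma-\lambda}{2\kappa_\gamma-\lambda}\in\Big[0,\frac12\Big)
 \quad\text{and}\quad
 \theta_\gamma=\frac{(\pi_\gamma-\lambda)(2\kappa_\gamma-\lambda)}{\lambda}\geq0.
\]
Direct substitution shows
\begin{equation}\label{eq:parameters}
 \sum_\gamma\theta_\gamma\delta_\gamma=\lambda,\qquad
 \theta_\gamma(1-2\delta_\gamma)=\pi_\gamma-\lambda,\qquad
 \frac{\delta_\gamma}{1-\delta_\gamma}+\frac{\lambda}{\kappa_\gamma}=1.
\end{equation}
The first two identities imply
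\begin{equation}\label{eq:shares}
 \theta_{+1}+\theta_{-1}=1\quad\text{and}\quad
 \theta_\gamma(1-\delta_\gamma)+\theta_{-\gamma}\delta_{-\gamma}=\pi_\gamma.
\end{equation}

We first color the continuous circle $\mathbb{R}/N\ZZ$, using half-open intervals throughout and ignoring empty ones.
Let $\Lambda=N/s$.
For $j=1,\ldots,s$ define
\[
 A_j=[(j-1)\Lambda,j\Lambda),\qquad G_j=2^{j-2s}\Lambda,\qquad g_j=2^{-j-2s}\Lambda.
\]
The arc $A_j$ is subdivided in three steps.
\begin{itemize}
 \item It is cut into $2^{2s-j}$ identical \emph{periods} of length $G_j$.
 Each period consists of a \emph{$\gamma$-stretch} of length $\theta_\gamma G_j$ for each of the two colors $\gamma$.
 \item Each $\gamma$-stretch is cut into $\lceil\theta_\gamma G_j/g_j\rceil$ equal \emph{blocks}, which have length at most $g_j$.
 \item Each block of a $\gamma$-stretch is cut into two \emph{pieces}.
 The first has color $\gamma$ and takes the fraction $1-\delta_\gamma$ of the block.
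 The second, the \emph{dust}, has color $-\gamma$.
\end{itemize}
By \eqref{eq:shares}, color $\gamma$ has share $\pi_\gamma$ in every period.
A period of $A_j$ has at most $G_j/g_j+2\leq2G_j/g_j$ blocks.
So $A_j$ has at most $4\Lambda/g_j=2^{2s+j+2}$ pieces, and the circle has at most $2^{3s+3}$.

We represent the point $p$ by the unit interval $[p,p+1)$.
If this interval lies in a single piece, then $p$ is \emph{clean} and receives the color of that piece.
At most $r$ clean points are red and at most $b$ are blue, so we can color the remaining points to reach exactly $r$ and $b$.
At most $2^{3s+3}$ points are not clean.
The colors of $p$ and $p+1$ can differ only if some piece ends in $(p,p+2)$.
Hence the resulting coloring $c$ has at most $2^{3s+4}$ runs.

Next we bound matchings between two arcs.
Let $i<j$, and let $X\subseteq A_j$ and $Y\subseteq A_i$ be intervals.
Consider an order-reversing matching of $h$ marked pairs, each joining a clean point in $X$ to a clean point in $Y$.
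We claim that
\begin{equation}\label{eq:two-arcs}
 h\leq\lambda(|X|+|Y|)+9\cdot2^{i-j}\Lambda.
\end{equation}
Split the pairs into \emph{groups} according to the stretch containing their endpoint in $X$.
Split each group into \emph{subgroups} according to the piece containing the endpoint in $Y$.
There are at most $2\Lambda/G_j$ groups.
Along the matching, a new subgroup begins only when the stretch or the piece changes, so there are at most $2\Lambda/G_j+4\Lambda/g_i$ subgroups in total.

Consider a group in a $\gamma$-stretch.
Let $X'\subseteq X$ and $Y'\subseteq Y$ be the smallest intervals containing the unit intervals of its endpoints.
Using the last identity in \eqref{eq:parameters}, we distribute a charge of $1$ for each pair of the group.
If its endpoint in $X$ is dust, then the pair charges $1$ to $X$.
Otherwise it charges $\delta_\gamma/(1-\delta_\gamma)$ to $X$ and $\lambda/\kappa_\gamma$ to $Y$.

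A pair of the second type has an endpoint of color $\sigma\gamma$ in $Y'$.
By periodicity, this color has measure at most $\kappa_\gamma(|Y'|+G_i)$ in $Y'$.
So the group charges at most $\lambda|Y'|+G_i$ to $Y$.

Within a subgroup, all endpoints in $X$ have the same color.
Suppose that their unit intervals span $X''\subseteq X'$.
Their number is at most $\delta_\gamma(|X''|+g_j)$ if they are dust, and at most $(1-\delta_\gamma)(|X''|+g_j)$ otherwise.
In both cases, the subgroup charges at most $\delta_\gamma|X''|+g_j$ to $X$.

The intervals $Y'$ of different groups are disjoint, and so are the intervals $X''$ of different subgroups.
The function on $A_j$ that equals $\delta_\gamma$ on $\gamma$-stretches has period $G_j$ and, by \eqref{eq:parameters}, mean $\lambda$.
The terms $\delta_\gamma|X''|$ therefore sum to at most $\lambda|X|+G_j$.
Adding all charges, we get
\[
 h\leq\lambda(|X|+|Y|)+\Lambda\Big(\frac{G_j}{\Lambda}+2\,\frac{G_i}{G_j}+2\,\frac{g_j}{G_j}+4\,\frac{g_j}{g_i}\Big).
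\]
Each of the four fractions is at most $2^{i-j}$, which proves \eqref{eq:two-arcs}.

Finally, take a rainbow \eqref{eq:rainbow} of marked pairs.
Discard the at most $2^{3s+3}$ pairs that have an endpoint which is not clean.
Classify each remaining pair $(p,q)$ by
\[
 D=\lfloor q/\Lambda\rfloor-\lfloor p/\Lambda\rfloor\in\{0,\ldots,s\}.
\]
As we move outwards through the rainbow, $q$ increases and $p$ decreases.
Thus all pairs of one class agree in both $\lfloor p/\Lambda\rfloor$ and $\lfloor q/\Lambda\rfloor$.
For $D=0$ and for $D=s$, all endpoints of the class lie in a single arc, so the class has at most $\Lambda/2$ pairs.
Every other class joins two arcs $A_i$ and $A_j$ with $j-i\in\{D,s-D\}$.
We apply \eqref{eq:two-arcs} to the two intervals spanned by its endpoints.
Over all classes, these intervals are disjoint and have total length at most $N$.
So the number of remaining pairs is at most
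\[
 \Lambda+\lambda N+9\Lambda\sum_{D=1}^{s-1}\big(2^{-D}+2^{D-s}\big)\leq\lambda N+19\Lambda,
\]
as required.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:matchings}]
Let $r\leq b$.
First assume that $\sigma=-1$, or that $\sigma=+1$ and $b\leq2r$.
Then $\lambda N\leq r$.
For $N\geq16$, Lemma~\ref{lem:UB} with $s=\lfloor(\log N)/4\rfloor$ provides a coloring $c$ with
\begin{equation}\label{eq:construction}
 \mathcal{O}(N^{3/4})\text{ runs}\qquad\text{and}\qquad\sm_\sigma(c)\leq\lambda N+\mathcal{O}(N/\log N).
\end{equation}
For $N<16$, any coloring satisfies \eqref{eq:construction}.

Conversely, let $c$ be any coloring, and note that it has at most $N$ runs.
If $\sigma=-1$, then $K=\sm_-(c)\leq r$, and Lemma~\ref{lem:LB} gives
\begin{equation}\label{eq:final-LB}
 \sm_-(c)\geq\lambda N+\frac{\lambda^2N}{192\log N}.
\end{equation}
If $\sigma=+1$, then either $K=\sm_+(c)+1$ exceeds $r$ or Lemma~\ref{lem:LB} applies.
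Hence
\[
 \sm_+(c)+1\geq\min\Big\{r,\ \lambda N+\frac{\lambda^2N}{192\log N}\Big\}\geq\lambda N.
\]
For $r=b=n$ we have $\lambda=1-1/\sqrt2$ for both signs, so both lower bounds are $(2-\sqrt2)n+\Omega(n/\log n)$.

It remains to treat $\sigma=+1$ with $b>2r$.
The blue points alone give $\sm_+(r,b)\geq\lfloor b/2\rfloor$.
For the upper bound, take the coloring \eqref{eq:construction} with $r'=\lceil b/2\rceil$ red and $b$ blue points, and delete $r'-r$ red points.
Since $r'+b-\sqrt{2r'b}\leq r'$, this shows $\sm_+(r,b)\leq b/2+\mathcal{O}(N/\log N)$.
\qed
\end{proof}

\section{Alternating Paths}
\label{sec:paths}

Let $\ap(c)$ be the largest number of vertices of an alternating path for the coloring $c$.
Kyn\v{c}l, Pach, and T\'oth~\cite{kpt-08} showed that $\ap(c)$ is close to $2\sm_-(c)$ when there are few runs.
We include a proof of their observation in the form that we need.

\begin{lemma}\label{lem:paths}
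If $c$ has $R$ runs, then $2\sm_-(c)\leq\ap(c)\leq2\sm_-(c)+2R+1$.
\end{lemma}
\begin{proof}
Let $e_1,\ldots,e_k$ be a bichromatic separated matching, ordered as in \eqref{eq:rainbow}.
Start by traversing $e_1$.
After traversing $e_i$, move to the endpoint of $e_{i+1}$ whose color differs from the current one, and traverse $e_{i+1}$.
The connecting segment is a side or a diagonal of the convex quadrilateral spanned by $e_i$ and $e_{i+1}$.
These quadrilaterals have disjoint interiors, so we get an alternating path with $2k$ vertices.

Conversely, let $u_1,\ldots,u_\ell$ be an alternating path with vertex set $U$.
We show by induction that each set $\{u_1,\ldots,u_i\}$ is an interval in the cyclic order of $U$.
If $u_{i+1}$ were not adjacent to this interval, then there would be unvisited points of $U$ on both sides of $u_iu_{i+1}$, and the rest of the path would cross that segment.

Call a vertex \emph{left} or \emph{right} according to the end at which it extends the interval, choosing arbitrarily for $u_1$ and $u_\ell$.
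Consider the $\lfloor\ell/2\rfloor$ segments $u_1u_2,u_3u_4,\ldots$\,.
Those joining a left and a right vertex form a rainbow, so there are at most $\sm_-(c)$ of them.
Each other segment joins two neighbors in the cyclic order of $U$, and the arc between these neighbors contains a color change.
These arcs are disjoint, so there are at most $R$ such segments.
Thus $\lfloor\ell/2\rfloor\leq\sm_-(c)+R$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:paths}]
Take $\sigma=-1$, so that $\lambda N=N-\sqrt{r^2+b^2}$.
Lemma~\ref{lem:paths}, combined with \eqref{eq:final-LB} and \eqref{eq:construction}, yields
\[
 2\lambda N+\frac{\lambda^2N}{96\log N}\leq\ap(r,b)\leq2\lambda N+\mathcal{O}\Big(\frac{N}{\log N}\Big).
\]
For $r=b=n$ we have $\lambda=1-1/\sqrt2$ and $2\lambda N=(4-2\sqrt2)n$.
\qed
\end{proof}

\section{Conclusions}

For points in convex position, we now know the leading terms for alternating paths and for both kinds of separated matchings.
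In the balanced case we also know the order of the second term.
The constants that Lemmas~\ref{lem:LB} and~\ref{lem:UB} give for this term are far apart, and we have not tried to optimize them.

\begin{question}
Does $\big(\ap(n,n)-(4-2\sqrt2)n\big)\cdot(\log n)/n$ converge, and if so, to what value?
\end{question}

Height functions depend on the cyclic order of the points.
For point sets in general position, no lower bound better than $n$ appears to be known~\cite{s-26}.

\begin{question}
Do any $n$ red and $n$ blue points in general position admit an alternating path with at least $(4-2\sqrt2)n$ vertices?
\end{question}

Finally, Lemma~\ref{lem:pattern} uses that two colors alternate from run to run.
It remains open how long a palindromic subsequence can be guaranteed in a circular word over three or more letters; see~\cite{mr-19} for upper bounds.

\end{document}
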